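\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}

\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\alt}{alt}
\DeclareMathOperator{\spn}{span}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ampl}{\mathcal{A}_{n,k,m}(Z)}
\newcommand{\hatA}{\widehat{\mathcal{A}}}
\newcommand{\Grtnn}{\Gr_{\ge 0}(k,n)}
\newcommand{\Grtp}{\Gr_{>0}(k,n)}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}[2]{\langle #1,#2\rangle}

\title{The amplituhedron is not always a ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

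\begin{document}

\begin{abstract}
We disprove the conjecture that every amplituhedron $\ampl$ is homeomorphic to a closed ball. For all $k\ge3$, $m\ge178$, and $n\ge k+m+9$, we construct a positive matrix $Z$ whose amplituhedron is not a topological manifold with boundary. We also prove the conjecture for $n=k+m+3$, and show that the singularity we construct cannot occur for generic $Z$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\noindent Many spaces defined by total positivity have the topology of a convex polytope. Galashin, Karp, and Lam~\cite{GKL} proved that the totally nonnegative Grassmannian is a closed ball, and the same is now known for all cell closures in totally nonnegative flag varieties~\cite{GKLreg,BH}. A linear image of a polytope is again a polytope, and it has been expected that the images of the totally nonnegative Grassmannian under positive linear maps are again balls. The purpose of this paper is to show that they need not be.

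\subsection{The ball conjecture}\label{intro:main}
Call a real matrix \emph{positive} (respectively, \emph{nonnegative}) if all of its maximal minors are positive (respectively, nonnegative). The \emph{totally nonnegative Grassmannian} $\Grtnn$ consists of the row spans of nonnegative $k\times n$ matrices of rank $k$. The row spans of positive matrices form a dense subset $\Grtp$~\cite{Pos}. Let $k,m\ge1$ and $n\ge k+m$, and let $Z$ be a positive $(k+m)\times n$ matrix. The \emph{amplituhedron} of Arkani-Hamed and Trnka~\cite{AT} is
\[
\ampl:=\{Z(V):V\in\Grtnn\}\subset\Gr(k,k+m).
\]
The \emph{ball conjecture} asserts that $\ampl$ is homeomorphic to a closed ball of dimension $km$ for every positive $Z$; see \cite[Section~1.3]{GKL}, \cite[Section~5.3]{BKX}, and \cite[Section~1.1]{Lam}.

The conjecture has been proved in many cases. For $k=1$ the amplituhedron is a cyclic polytope~\cite{Stu}, and the case $m=1$ is due to Karp and Williams~\cite{KW}. Theorems~1.1 and~1.2 of~\cite{GKL} treat $n=k+m$, and the cyclically symmetric $Z$ for even $m$. Blagojevi\'c, Galashin, Pali\'c, and Ziegler~\cite{BGPZ} settled $n=k+m+1$ for even $m$. Bloch and Karp~\cite{BK} proved the conjecture for twisted Vandermonde matrices $Z$, a class which covers all amplituhedra with $n\le k+m+2$. Most recently, Lam~\cite{Lam} proved it for $m=4$, using the BCFW triangulation of Even-Zohar, Lakrec, and Tessler~\cite{ELT}; he also reports a proof for $m=2$ by Hernandez Juan~\cite{HJ}. Our main result is that the conjecture is false in general.

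\begin{thm}\label{thm:main}
Let $k\ge3$, $m\ge178$, and $n\ge k+m+9$. There is a positive $(k+m)\times n$ matrix $Z$ such that $\ampl\times\RR^N$ is not a topological manifold with boundary for any $N\ge0$. In particular, $\ampl$ is not homeomorphic to a closed ball.
\end{thm}

Twisted Vandermonde matrices exist in every size, so in this range the homeomorphism type of $\ampl$ depends on $Z$. We have not optimized the constants $178$ and $9$.

The proof produces a point of $\ampl$ with exactly three preimages in $\Grtnn$. Near this point the amplituhedron is a union of three pieces, which overlap in pairs and surround a subspace of codimension two. The interior of the amplituhedron locally misses this subspace, but contains arbitrarily small loops around it.

\subsection{Projections with a small kernel}\label{intro:small}
The smallest kernel of a matrix $Z$ in Theorem~\ref{thm:main} has dimension $9$. In the other direction, we extend the range of~\cite[Corollary~7.22]{BK} by one.

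\begin{thm}\label{thm:three}
If $n=k+m+3$, then $\ampl$ is homeomorphic to a closed ball of dimension $km$ for every positive $Z$.
\end{thm}

\subsection{Generic amplituhedra}\label{intro:generic}
Our matrices $Z$ satisfy certain algebraic relations. This is unavoidable for a singularity that survives multiplication by $\RR^N$.

\begin{thm}\label{thm:generic}
Fix $n,k,m$. For all positive $Z$ outside a proper algebraic subset, the space $\ampl\times\RR^{(k+m)n}$ is a topological manifold with boundary.
\end{thm}

We do not know whether $\ampl$ is a ball for generic $Z$, or whether it is contractible for all $Z$. We also leave open the remaining small parameters in the ball conjecture, notably $k=2$.

\subsection{Outline}
In Section~\ref{sec:pinch} we define a configuration called a \emph{pinch}, and show that it prevents an amplituhedron from being a manifold (Lemma~\ref{lem:top}). We construct pinches for $k=3$ and $n=m+12$ in Section~\ref{sec:construction}, and deduce Theorem~\ref{thm:main} in Section~\ref{sec:extend} by increasing $n$ and $k$. Theorems~\ref{thm:three} and~\ref{thm:generic} are proved in Sections~\ref{sec:three} and~\ref{sec:generic}.

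\section{Pinches}\label{sec:pinch}

\subsection{Positive matrices}
Let $\Mat(p,n)$ be the space of real $p\times n$ matrices, and set $[n]:=\{1,\dots,n\}$. We write $M_i$ for the $i$th column of $M$, and $\alt(M)$ for the matrix with columns $(-1)^iM_i$. Sign changes of a vector are counted after deleting its zero entries. Thus a limit of vectors with at most $q$ sign changes has at most $q$ sign changes. We use the following classical facts; see~\cite{GK} and~\cite[Section~1]{Karp}.

\begin{lem}\label{lem:classical}\leavevmode
\begin{enumerate}[(i)]
\item Every vector in a subspace $V\in\Grtnn$ has at most $k-1$ sign changes.
\item Every nonzero vector in the kernel of a positive $p\times n$ matrix has at least $p$ sign changes.
\item For $0<\ell<n$, the kernels of positive $(n-\ell)\times n$ matrices are exactly the row spans of the matrices $\alt(B)$ with $B\in\Mat(\ell,n)$ positive.
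\end{enumerate}
\end{lem}

We also need an explicit form of the standard way to insert a column.

\begin{lem}\label{lem:insert}
Let $M\in\Mat(p,n)$ be positive, with $p\le n$, and let $j\in[n]$. Set $M_{i+n}:=(-1)^{p-1}M_i$ and
\[
M(\xi):=\sum_{q=1}^{n-1}(-1)^{q-1}\xi^qM_{j+q}.
\]
For small $\xi>0$, the matrix remains positive if we insert $M_j+M(\xi)$ immediately after $M_j$, or if we insert $M_j-M(\xi)$ immediately before $M_j$.
\end{lem}

\begin{proof}
The signed cyclic shift of the columns preserves positivity, so we may assume $j=1$. A minor that uses the new column but not $M_1$ tends to a minor of $M$ as $\xi\to0$. A minor that uses both equals $\det(M_1,M(\xi),M_{i_3},\dots,M_{i_p})$. Its lowest-order term comes from the least $q\ge1$ with $q+1\notin\{i_3,\dots,i_p\}$. Sorting the columns of that term takes $q-1$ transpositions, so the term is positive.
\end{proof}

In particular, a matrix obtained from a positive matrix by repeating columns and inserting zero columns can be made positive by an arbitrarily small change in the new columns alone.

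For $C\in\Mat(k,n)$ and $j\in[n]$, define the closed convex cone
\[
I_j(C):=\{v\in\RR^k:\text{replacing $C_j$ by $v$ gives a nonnegative matrix}\}.
\]
We say that a linear functional is \emph{positive on} a cone if it is positive at every nonzero element of the cone.

\begin{lem}\label{lem:open}
The set of pairs $(\theta,C)$ such that $\theta$ is positive on $I_j(C)$ is open.
\end{lem}

\begin{proof}
The triples $(\theta,C,v)$ with $\|v\|=1$, $v\in I_j(C)$, and $\theta(v)\le0$ form a closed set. Since the unit sphere is compact, its projection to the pairs $(\theta,C)$ is closed.
\end{proof}

\subsection{The obstruction}
From now on, $a,b,c$ denote distinct elements of $\{1,2,3\}$.

\begin{defn}\label{dfn:pinch}
Let $k\ge3$, and let $Z\in\Mat(k+m,n)$ be positive. Suppose that for each $a$ we are given a nonnegative matrix $C^a\in\Mat(k,n)$ of rank $k$, a set $J_a\subset[n]$, and a linear functional $\eta^a$ on $\Mat(k,k+m)$. For $v\in\RR^k$ put $\eta^a_j(v):=\eta^a(vZ_j^T)$, so that $\eta^a(CZ^T)=\sum_j\eta^a_j(C_j)$. These data form a \emph{pinch} for $Z$ if the following hold.
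\begin{enumerate}[(1)]
\item\label{P1} The matrix $Y:=C^aZ^T$ is independent of $a$, and $C^1,C^2,C^3$ are the only matrices $C$ with row span in $\Grtnn$ and $CZ^T=Y$.
\item\label{P2} We have $\eta^1+\eta^2+\eta^3=0$.
\item\label{P3} We have $|J_a|>n-k-m$. If $j\in J_a$, then $C^a_j=0$ and $\eta^a_j$ is positive on $I_j(C^a)$. If $j\notin J_a$, then $\eta^a_j=0$.
\item\label{P4} There are matrices $D^{ab}\in\Mat(k,n)$ with $D^{ab}Z^T=D^{ba}Z^T$ and $\eta^a(D^{ab}Z^T)>0$, such that $C^a+sD^{ab}+s'D^{ac}$ is nonnegative for all small $s,s'\ge0$.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:top}
If $Z$ has a pinch, then $\ampl\times\RR^N$ is not a topological manifold with boundary for any $N\ge0$.
\end{lem}

\begin{proof}
Let $\hatA\subset\Mat(k,k+m)$ be the set of matrices whose row span lies in $\ampl$. It consists of the products $CZ^T$ where $C$ has row span in $\Grtnn$. It is a locally trivial $\GL_k(\RR)$-bundle over $\ampl$, so it suffices to show that $\hatA\times\RR^N$ is not a manifold with boundary. The interior of $\hatA$ is dense in $\hatA$, because $C\mapsto CZ^T$ is an open map and $\Grtp$ is dense in $\Grtnn$.

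By~\eqref{P2}, the map $\eta:=(\eta^1,\eta^2,\eta^3)$ takes values in the plane $H:=\{x\in\RR^3:x_1+x_2+x_3=0\}$. Its kernel $\Lambda$ contains $Y$ by~\eqref{P3}. The point $u^{ab}:=\eta(D^{ab}Z^T)$ has positive $a$th and $b$th coordinates. Let $f=\sum f_ix_i$ be a functional that is nonzero on $H$, and choose $c$ with $f_c$ maximal. Then
\[
f(u^{ab})=(f_a-f_c)u^{ab}_a+(f_b-f_c)u^{ab}_b<0.
\]
Hence the triangle with vertices $u^{12},u^{13},u^{23}$ contains the origin of $H$ in its interior, and $\Lambda$ has codimension two. Let $\Gamma_s$ be the boundary of the triangle with vertices $Y+sD^{ab}Z^T$. For $s>0$, it is a noncontractible loop in the complement of $\Lambda$. By~\eqref{P4}, it lies in $\hatA$ when $s$ is small.

Let $S_a:=\{CZ^T:C\in\Mat(k,n),\ C_j=0\text{ for all }j\in J_a\}$. Fewer than $k+m$ indices lie outside $J_a$, so $S_a$ is a linear subspace of codimension at least $k\ge3$.

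\begin{claim}
There is a neighborhood $U$ of $Y$ such that $\hatA\cap\Lambda\cap U\subset S_1\cup S_2\cup S_3$.
\end{claim}

\begin{proof}[Proof of Claim]
Otherwise there is a sequence of matrices $C$, with row spans in $\Grtnn$, such that $CZ^T\in\Lambda\setminus(S_1\cup S_2\cup S_3)$ and $CZ^T\to Y$. If it were unbounded, a limit of $C/\|C\|$ would have a nonzero row in $\ker Z$ with at most $k-1$ sign changes, contrary to Lemma~\ref{lem:classical}. So by~\eqref{P1}, we may assume that $C\to C^a$ for some $a$. Eventually $C$ has a positive minor, and is therefore nonnegative. Then $C_j\in I_j(C)$ for all $j$. By Lemma~\ref{lem:open}, eventually each term of
\begin{equation}\label{eq:squeeze}
0=\eta^a(CZ^T)=\sum_{j\in J_a}\eta^a_j(C_j)
\end{equation}
is positive unless $C_j=0$. Thus $CZ^T\in S_a$, a contradiction.
\end{proof}

Suppose that $\hatA\times\RR^N$ is a manifold with boundary. Its interior in the ambient vector space is dense in it, so it has the dimension of that space. Choose an open neighborhood $X\subset U\times\RR^N$ of $(Y,0)$ in this manifold which is homeomorphic to a Euclidean space or a closed half-space. The manifold interior $X^\circ$ of $X$ is contractible, and is open in the ambient space by invariance of domain. Thus $X^\circ\cap(\Lambda\times\RR^N)$ is open in $\Lambda\times\RR^N$. By the claim it lies in three subspaces of smaller dimension, so it is empty.

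For small $s>0$, the loop $\Gamma_s\times\{0\}$ lies in $X$. It can be pushed into $X^\circ$ by a homotopy so small that it avoids $\Lambda\times\RR^N$, and it can then be contracted in $X^\circ$. This contracts $\Gamma_s$ in the complement of $\Lambda$, which is impossible.
\end{proof}

\section{Three convex polygons}\label{sec:construction}

\noindent We now construct pinches with $k=3$. They have two further properties, which are needed in Section~\ref{sec:extend}. Call a pinch with $k=3$ \emph{extendable} if:
\begin{enumerate}[(1)]
\setcounter{enumi}{4}
\item\label{P5} for each $a$, the columns of $C^a$ outside $J_a$ form a positive matrix, and include the first column and the last three columns; and
\item\label{P6} for some $j\in J_1\cap J_2$, the list $\eta^3_j,\eta^3_{j+1},\dots,\eta^3_n$ has a first nonzero member, and this functional or its negative is positive on $I_j(C^3)$.
\end{enumerate}

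\begin{prop}\label{prop:base}
For every $n\ge190$, some positive $(n-9)\times n$ matrix has an extendable pinch.
\end{prop}

We picture the columns of a nonnegative $3\times n$ matrix as the vertices of a convex polygon. When $\ker Z$ has dimension $9$, the solutions of $CZ^T=Y$ are parametrized by the $27$-dimensional space $\Mat(3,9)$. We will use $25$ blocks of nearly collinear vertices to confine the convex solutions to a plane. Another $18$ blocks cut this plane down to three points, and support the functionals $\eta^a$.

\subsection{A pencil of sextics}\label{sec:pencil}
Let $T$ be the Chebyshev polynomial with $T(\cos s)=\cos 6s$, and put
\[
P_1:=T,\qquad P_2:=T+\tfrac12,\qquad P_3:=-2T-\tfrac12.
\]
These polynomials sum to zero. The set $R_a$ of roots of $P_a$ consists of six real numbers, and the three sets are disjoint. Let $R$ be their union; its largest element lies in $R_1$. Set $x_1:=0$, $x_2:=-P_3$, and $x_3:=P_2$, so that $x_a-x_b=\pm P_c$.

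Let $\gamma(t):=(1,t,t^2)^T$ and $\beta(t):=(1,t,\dots,t^8)^T$. Define $L_1,L_2,L_3\in\Mat(3,9)$ by
\[
L_a\beta(t)=x_a(t)\gamma(t).
\]
They span the affine plane $\mathcal L$ of matrices $L_\lambda:=\sum_a\lambda_aL_a$ with $\sum_a\lambda_a=1$. For $r\in R_c$ we have $x_a(r)=x_b(r)\ne x_c(r)$. Write $x_c(r)-x_a(r)=\eps_r\nu_r$, with $\eps_r=\pm1$ and $\nu_r>0$. Then
\begin{equation}\label{eq:middle}
\eps_r(L_\lambda-L_a)\beta(r)=\lambda_c\nu_r\gamma(r)\qquad\text{for }r\in R_c.
\end{equation}

For $r\in R$, put $w^a_r:=P_a(r)/(P_1P_2P_3)'(r)$. Then $w^1_r+w^2_r+w^3_r=0$, and $w^a_r=0$ if and only if $r\in R_a$. Summing the residues of $f/(P_bP_c)$ gives
\begin{equation}\label{eq:residue}
\sum_{r\in R}w^a_rf(r)=0\qquad\text{for every polynomial $f$ of degree at most $10$.}
\end{equation}
We say that $r\in R_c$ has \emph{type} $(a,b,c)$ if $\eps_rw^a_r>0>\eps_rw^b_r$. Taking $f=x_c-x_a$ in~\eqref{eq:residue} gives $\sum_{r\in R_c}\eps_rw^a_r\nu_r=0$. Hence \emph{all six types occur}.

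Define the functional $h_t(v):=v_3-2tv_2+t^2v_1$ on $\RR^3$. Since $h_t(\gamma(s))=(s-t)^2$, its kernel is the tangent line to the parabola $\gamma$ at $t$. For $E\in\Mat(3,9)$, the polynomial $h_t(E\beta(t))$ has degree at most $10$. Therefore
\begin{equation}\label{eq:stress}
\sum_{r\in R}w^a_r\,h_r(E\beta(r))=0\qquad\text{for all }E\in\Mat(3,9).
\end{equation}

\subsection{Vectors near the moment curve}
Fix $25$ real numbers larger than every element of $R$, and call them \emph{walls}. We identify a functional $g$ on $\RR^3$ with the polynomial $g(\gamma(s))$, and likewise identify functionals on $\RR^9$ with polynomials of degree at most $8$. Thus $h_t$ is the monic quadratic $(s-t)^2$, and $g\circ L_a$ is the product $gx_a$. For $r\in R$ of type $(a,b,c)$, define
\[
\phi_r:=-\eps_r\,h_r\circ(L_b-L_a),\qquad \psi_r:=-\eps_r\,h_r\circ(L_c-L_a).
\]

\begin{lem}\label{lem:vectors}
There are vectors $y_r^\pm\in\RR^9$ for $r\in R$, and for each wall $t$ a vector $y_t\in\RR^9$ and a monic quadratic $g_t$ arbitrarily close to $h_t$, with the following properties.
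\begin{enumerate}[(i)]
\item The triples $y_r^-,\beta(r),y_r^+$ in increasing order of $r$, followed by the vectors $y_t$ in increasing order of $t$, are the columns of a positive matrix.
\item A matrix $L$ lies in $\mathcal L$ if and only if $g_t((L-L_1)y_t)=0$ for all walls $t$.
\item We have $\psi_r(y_r^\pm)=\pm1$, and the numbers $\omega_r^\pm:=-\phi_r(y_r^\pm)$ satisfy $0<\omega_r^+<3\omega_r^-$.
\end{enumerate}
\end{lem}

\begin{proof}
List the triples $\beta(r),\beta'(r),\beta''(r)/2$, followed by the vectors $\beta(t)$ at the walls. A maximal minor that uses an initial segment of each triple is a confluent Vandermonde determinant, and so is positive. We will replace $\beta'(r)$, $\beta''(r)/2$, and $\beta(t)$ by vectors $u_r$, $v_r$, and $y_t$, taken from neighborhoods so small that these minors stay positive.

We first choose $y_t$. Let $O$ be the allowed open neighborhood of $\beta(t)$, and let $G$ be a small convex open neighborhood of $h_t$ among monic quadratics. Call $(g,y)\in G\times O$ \emph{admissible} if the functionals $gP_1$ and $gP_2$ vanish at $y$. In that case $E\mapsto g(Ey)$ vanishes on $\mathcal L-L_1$. The pair $(h_t,\beta(t))$ is admissible. Since $gP_1$ and $gP_2$ are linearly independent, their common kernel varies continuously with $g$. After shrinking $G$, it therefore meets $O$ for every $g\in G$.

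Suppose that $E\in\Mat(3,9)$ satisfies $g(Ey)=0$ for all admissible pairs. For each $g\in G$, the functional $g\circ E$ vanishes on a nonempty open subset of the common kernel. Hence $g\circ E=gx_g$ for some $x_g\in\spn(P_1,P_2)$. If $g\ne\tilde g$ in $G$ have midpoint $\bar g$, then linearity gives
\[
g\cdot(x_g-x_{\bar g})=\tilde g\cdot(x_{\bar g}-x_{\tilde g}).
\]
A ratio of two nonzero elements of $\spn(P_1,P_2)=\spn(1,T)$ is a rational function of degree $0$ or $6$, whereas $g/\tilde g$ has degree $1$ or $2$. So both sides vanish, and $x_g$ is independent of $g$. As $G$ spans the dual of $\RR^3$, we conclude that $E\in\mathcal L-L_1$. Thus at each wall, the functionals $E\mapsto g(Ey)$ of admissible pairs span the annihilator of $\mathcal L-L_1$, which has dimension $25$. Choosing the pairs $(g_t,y_t)$ one wall at a time, we obtain a basis of this annihilator. This proves~(ii).

Now let $r\in R$. The polynomial $\phi_r$ vanishes at $r$ to order exactly $3$, and $\psi_r$ to order exactly $2$. So these functionals are linearly independent, both vanish at $\beta(r)$ and $\beta'(r)$, and $\phi_r$ vanishes at $\beta''(r)$. We may therefore choose $u_r$ and $v_r$ with
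\[
\phi_r(u_r)=0,\qquad\psi_r(u_r)>0,\qquad\phi_r(v_r)<0.
\]
For small $\sigma>0$, set $z_r^\pm:=\beta(r)\pm\sigma u_r+\sigma^2v_r$ and $y_r^\pm:=z_r^\pm/|\psi_r(z_r^\pm)|$. Then $\psi_r(y_r^\pm)=\pm1$, and
\[
\omega_r^\pm=\frac{-\sigma\phi_r(v_r)}{\psi_r(u_r)\pm\sigma\psi_r(v_r)}.
\]
These two numbers are positive, and their ratio tends to $1$ as $\sigma\to0$, proving~(iii). Finally, consider the exterior product of one, two, or three of the vectors $z_r^-,\beta(r),z_r^+$, taken in order. Its lowest-order term in $\sigma$ is a positive multiple of $\beta(r)$, $\beta(r)\wedge u_r$, or $\beta(r)\wedge u_r\wedge v_r$, respectively. Hence (i) holds for small $\sigma$.
\end{proof}

\subsection{An affine family of polygons}\label{sec:family}
We divide $[n]$ into consecutive blocks, labeled in increasing order by real numbers called \emph{sites}. Each root $r\in R$ and each wall is a site with a block of size four. The remaining sites, called \emph{spacers}, have blocks of size one. Let $j(r)$ be the third index in the block of the root $r$. By placing at most one spacer just before each root, we arrange that
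\[
(-1)^{j(r)}=\eps_r\qquad\text{for all }r\in R.
\]
This uses at most $5\cdot18+4\cdot25=190$ indices. The rest are given to spacers beyond the last wall. Set $J_a:=\{j(r):r\in R\setminus R_a\}$, so that $|J_a|=12$ and $|J_a\cap J_b|=6$.

Put $g_t:=h_t$ for sites $t$ that are not walls. At the site $t$, we use the coordinates $(v_1,\,v_2-tv_1,\,g_t(v))$ on $\RR^3$, and call the last one the \emph{height}. This change of coordinates has determinant $1$. Let $\pt{s}{y}_t$ be the vector with coordinates $(1,s,y)$; thus $\pt00_r=\gamma(r)$ for $r\in R$. Take the $g_t$ in Lemma~\ref{lem:vectors} close enough to $h_t$, and then $\rho>0$ small enough, that the intervals $[t-2\rho,t+2\rho]$ are disjoint and
\begin{equation}\label{eq:edges}
g_{t'}(\pt s0_t)>0\qquad\text{for all sites $t\ne t'$ and all $|s|\le2\rho$.}
\end{equation}
In the plane $v_1=1$, the lines $g_t=0$ are graphs of affine functions. By~\eqref{eq:edges}, the points $\pt s0_t$ with $|s|\le2\rho$ lie on the graph of their maximum, in the interior of the edge belonging to $t$. This has the following consequence.
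\begin{equation}\label{eq:convex}
\parbox{0.8\textwidth}{Three distinct points of this form, taken from left to right, have positive determinant unless they all belong to the same site.}
\end{equation}

Fix $\kappa\in(0,1)$ smaller than all the numbers $\omega_r^\pm/3$. For $\mu>0$ and $\delta\in[0,1]$, define $Q\in\Mat(3,n)$ and $B^\circ\in\Mat(9,n)$ block by block, using the coordinates of each site:
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{l|l|l}
\text{site}&\text{columns of }Q&\text{columns of }B^\circ\\ \hline
\text{spacer}&\pt00&0\\
\text{wall }t&\pt{-2\rho}{0},\ \pt{-\rho}{-\mu\delta},\ \pt{0}{-\mu\delta},\ \pt{\rho}{0}&0,\ \mu y_t,\ \mu y_t,\ 0\\
\text{root }r&\pt{-2\rho}{\tfrac54\mu\kappa},\ \pt{-\rho}{\mu\kappa},\ 0,\ \pt{\rho}{\mu\kappa}&0,\ \mu y_r^-,\ \beta(r),\ \mu y_r^+
\end{array}
\]
Put $L_{(i)}:=L_a$ if $i$ lies in the block of a root of type $(a,b,c)$, and $L_{(i)}:=L_1$ otherwise. For $L\in\Mat(3,9)$ and $B\in\Mat(9,n)$, let $C(L,\delta,B)$ be the matrix with columns
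\[
Q_i+(-1)^i(L-L_{(i)})B_i\qquad(i\in[n]).
\]
As a function of $L$, it is a constant plus $L\alt(B)$.

\begin{lem}\label{lem:polygons}
The following hold for all sufficiently small $\mu>0$.
\begin{enumerate}[(i)]
\item For $0<\delta\le1$, the columns of $C(L_a,\delta,B^\circ)$ indexed by $J_a$ are zero, and the other columns form a positive matrix.
\item If no two maximal minors of $C(L,0,B^\circ)$ have opposite signs, then $L\in\{L_1,L_2,L_3\}$.
\item Let $r$ have type $(a,b,c)$, and put $I^e:=I_{j(r)}(C(L_e,0,B^\circ))$ for $e\in\{a,b,c\}$. Then $h_r$ is positive on $I^a$, and $-h_r$ is positive on $I^b$. For each root $r'\ne r$, the functional $h_{r'}$ is positive on $I^c$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $r$ have type $(a,b,c)$, and abbreviate $\omega^\pm:=\omega_r^\pm$. Denote the columns of $C(L_\lambda,\delta,B^\circ)$ in its block by $o,p^-,p,p^+$. By~\eqref{eq:middle} and Lemma~\ref{lem:vectors}(iii),
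\begin{equation}\label{eq:heights}
o=\pt{-2\rho}{\tfrac54\mu\kappa}_r,\qquad p=\lambda_c\nu_r\pt00_r,\qquad h_r(p^\pm)=\mu(\kappa-\omega^\pm\lambda_b\pm\lambda_c).
\end{equation}
The first two coordinates of $p^\pm$ are $(1,\pm\rho)+O(\mu)$, uniformly on the triangle $\lambda_1,\lambda_2,\lambda_3\ge0$.

(i) The statement about zero columns follows from~\eqref{eq:heights}. Consider a minor formed from the other columns. If they do not all lie in one block, then it has a positive limit as $\mu\to0$ by~\eqref{eq:convex}, and the convergence is uniform in $\delta$.

Within a root block, divide the heights by $\mu$ and let $\mu\to0$. Up to positive scalars, the nonzero columns tend to points in the plane $v_1=1$. The slopes of the segments joining consecutive points, multiplied by $\rho$, are
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{ll}
-\kappa/4,\quad 0&\text{for }L=L_a,\\
-\kappa/4-\omega^-,\quad(\omega^--\omega^+)/2\qquad&\text{for }L=L_b,\\
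-\kappa/4-1,\quad1-\kappa,\quad1+\kappa&\text{for }L=L_c.
\end{array}
\]
Each sequence is strictly increasing, so the minors within the block are positive. Within a wall block, the heights are exactly $0,-\mu\delta,-\mu\delta,0$ by Lemma~\ref{lem:vectors}(ii). Dividing them by $\mu\delta$ gives a matrix independent of $\delta$, and the same argument applies with the sequence $-1,0,1$.

(ii) Here $\delta=0$. The first columns of three wall blocks have positive determinant, so the matrix is nonnegative. At a wall $t$ we have $\det(\pt{-2\rho}0_t,v,\pt\rho0_t)=-3\rho\,g_t(v)$, so both middle columns have height at most zero. These heights are $\pm\mu\,g_t((L-L_1)y_t)$, with opposite signs, and hence vanish. Thus $L=L_\lambda$ for some $\lambda$, by Lemma~\ref{lem:vectors}(ii). Taking the determinant of $p$ with the first columns of two wall blocks shows that $\lambda_c\ge0$. This holds for every $c$.

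Choose $b$ with $\lambda_b\ge1/3$. For each $c\ne b$ there is a root $r$ of type $(a,b,c)$. At that root, \eqref{eq:heights} gives
\[
\mu^{-1}\det(p^-,\gamma(r),p^+)=\rho\bigl(2\kappa-(\omega^-+\omega^+)\lambda_b\bigr)+O(\mu).
\]
By the choice of $\kappa$, this is negative for small $\mu$, uniformly in $\lambda$. Since $\det(p^-,p,p^+)\ge0$, we get $\lambda_c=0$. Therefore $L=L_b$.

(iii) Take $L=L_e$, and let $z$ be the last column of the matrix. It is independent of $\mu$, and $h_r(z)>0$ by~\eqref{eq:edges}. Since $\det(p^-,p^+,z)>0$, we can write a nonzero $v\in I^e$ as
\[
v=\alpha^-p^-+\alpha^+p^+-\zeta z.
\]
The minors $\det(v,p^+,z)$, $\det(p^-,v,z)$, and $\det(p^-,v,p^+)$ are nonnegative, so $\alpha^-,\alpha^+,\zeta\ge0$. The inequality $\det(o,p^-,v)\ge0$ gives
\[
\zeta\le\chi\alpha^+,\qquad\text{where }\chi:=\frac{\det(o,p^-,p^+)}{\det(o,p^-,z)}.
\]
In particular $\alpha^-+\alpha^+>0$. As $\mu\to0$, the denominator of $\chi$ tends to $\rho h_r(z)>0$, and the numerator is $O(\mu)$.

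If $e=a$, then $p^\pm=\pt{\pm\rho}{\mu\kappa}_r$, and the numerator equals $\rho\mu\kappa/2$. So $\chi h_r(z)<\mu\kappa$ for small $\mu$, and
\[
h_r(v)\ge\alpha^-\mu\kappa+\alpha^+(\mu\kappa-\chi h_r(z))>0.
\]
If $e=b$, then $h_r(p^\pm)=\mu(\kappa-\omega^\pm)<0$, so $h_r(v)<0$. If $e=c$, then $h_{r'}(p^\pm)$ have positive limits by~\eqref{eq:edges}, while $\chi\to0$. So $h_{r'}(v)>0$ for small $\mu$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:base}}
Fix $\mu$ as in Lemma~\ref{lem:polygons}. We consider only matrices $B\in\Mat(9,n)$ with $B_{j(r)}=\beta(r)$ for all $r\in R$. For such $B$, the columns of $C(L_a,\delta,B)$ indexed by $J_a$ are zero. Define functionals on $\Mat(3,n)$ by
\[
\theta^a(C):=\sum_{r\in R}\eps_rw^a_r\,h_r(C_{j(r)}).
\]
They sum to zero. By~\eqref{eq:stress}, they vanish on all matrices $E\alt(B)$. Since $\theta^a(C(L_a,\delta,B))=0$, it follows that
\begin{equation}\label{eq:theta}
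\theta^a(C(L,\delta,B))=0\qquad\text{for all }L.
\end{equation}
By Lemma~\ref{lem:polygons}(iii) and the definition of type, $\eps_rw^a_rh_r$ is positive on $I_{j(r)}(C(L_a,0,B^\circ))$ whenever $j(r)\in J_a$.

\begin{claim}
For $(\delta,B)$ sufficiently close to $(0,B^\circ)$, the row span of $C(L,\delta,B)$ can lie in $\Gr_{\ge0}(3,n)$ only if $L\in\{L_1,L_2,L_3\}$.
\end{claim}

\begin{proof}[Proof of Claim]
Take a sequence of counterexamples $(L,\delta,B)$ with $(\delta,B)\to(0,B^\circ)$. Suppose first that $L$ is unbounded. Dividing by $\|L\|$ and passing to a limit, we find $E\ne0$ such that each row of $E\alt(B^\circ)$ has at most two sign changes. Any nine of the vectors $y_t$ are linearly independent, so a nonzero row of $E$ is nonzero on at least $17$ of them. Each of these gives a sign change within its wall block, a contradiction.

So we may assume that $L$ converges. By Lemma~\ref{lem:polygons}(ii), the limit is some $L_a$. The matrices $C(L,\delta,B)$ then tend to $C(L_a,0,B^\circ)$, and are eventually nonnegative. As in~\eqref{eq:squeeze}, Lemma~\ref{lem:open} and~\eqref{eq:theta} force their columns indexed by $J_a$ to vanish. Thus $(L-L_a)\beta(r)=0$ for twelve values of $r$, and $L=L_a$, a contradiction.
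\end{proof}

By Lemma~\ref{lem:open}, the conclusions of Lemma~\ref{lem:polygons}(iii) also persist for $(\delta,B)$ near $(0,B^\circ)$. Fix a small $\delta>0$. By Lemmas~\ref{lem:vectors}(i) and~\ref{lem:insert}, we can take $B$ to be positive and arbitrarily close to $B^\circ$. Take it so close that the claim and these conclusions apply, and that the columns of
\[
C^a:=C(L_a,\delta,B)
\]
outside $J_a$ still form a positive matrix. Let $Z$ be a positive matrix whose kernel is the row span of $\alt(B)$, and define $\eta^a$ by $\eta^a(CZ^T):=\theta^a(C)$.

The matrices $C$ with $CZ^T=C^1Z^T$ are exactly the matrices $C(L,\delta,B)$, so the claim gives~\eqref{P1}. Conditions \eqref{P2}, \eqref{P3}, and~\eqref{P5} hold by construction. For~\eqref{P6}, take $j=j(r)$ with $r\in R_3$. Since the largest root is not in $R_3$, the list in~\eqref{P6} has a first nonzero member. It is a multiple of $h_{r'}$ for a root $r'>r$, so the last part of Lemma~\ref{lem:polygons}(iii) applies.

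It remains to check~\eqref{P4}. By Lemma~\ref{lem:insert}, we can fill in the zero columns of $C^a$ to obtain a positive matrix $F^a$. Let $a<b$. The six columns of $B$ indexed by $J_a\cap J_b$ are linearly independent, so some matrix $E\alt(B)$ agrees with $F^a-F^b$ in these columns. Let $D^{ab}$ agree with $F^a$ in the columns $J_a$, and with $F^b+E\alt(B)$ elsewhere. Put $D^{ba}:=D^{ab}-E\alt(B)$. Then $D^{ab}Z^T=D^{ba}Z^T$, and $D^{ba}$ agrees with $F^b$ in the columns $J_b$.

Now let $a$ be arbitrary, and let $s,s'\ge0$ be small and not both zero. Dividing the columns $J_a$ of $C^a+sD^{ab}+s'D^{ac}$ by $s+s'$ gives a matrix close to $F^a$. So $C^a+sD^{ab}+s'D^{ac}$ is positive. Taking $s'=0$ and using Lemma~\ref{lem:open}, we obtain $s\,\eta^a(D^{ab}Z^T)=\theta^a(C^a+sD^{ab})>0$.\qed

\section{Increasing the parameters}\label{sec:extend}

\noindent Throughout this section, $m\ge2$ is fixed.

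\subsection{Increasing \texorpdfstring{$n$}{n}}

\begin{lem}\label{lem:n}
If a positive matrix $Z\in\Mat(3+m,n)$ has an extendable pinch, then so does some positive matrix $Z'\in\Mat(3+m,n+1)$.
\end{lem}

\begin{proof}
Take $j$ as in~\eqref{P6}. Form $Z'$ by inserting the column $Z_*:=Z_j\pm Z(\xi)$ next to $Z_j$, as in Lemma~\ref{lem:insert}; the old columns keep their labels. Insert a zero column at position $*$ in each $C^a$ and $D^{ab}$, add $*$ to each $J_a$, and keep the functionals $\eta^a$.

If $j\in J_a$, then $\eta^a_*\to\eta^a_j$ as $\xi\to0$. The only other possibility is that $a=3$ and $\eta^3_j=0$. In that case, let $\eta^3_{j+q}$ be the functional in~\eqref{P6}. Then $\xi^{-q}\eta^3_*\to\pm(-1)^{q-1}\eta^3_{j+q}$. We can therefore choose the sign in $Z_*$ so that, for every $a$, a positive multiple of $\eta^a_*$ converges to a functional that is positive on $I_j(C^a)$. The cone of the enlarged matrix $C^a$ at position $*$ is contained in $I_j(C^a)$, and the cones at the old positions are unchanged. Hence \eqref{P2}--\eqref{P5} hold for small $\xi$, and~\eqref{P6} holds with $*$ in place of $j$.

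Suppose that~\eqref{P1} fails along a sequence $\xi\to0$, and let $C$ be the corresponding additional solutions of $CZ'^T=Y$. We may assume that their row spans converge to some $V\in\Gr_{\ge0}(3,n+1)$. Let $\pi:\RR^{n+1}\to\RR^n$ add coordinate $*$ to coordinate $j$. This map does not increase the number of sign changes. We have $Z'\to Z\pi$, so $Z\pi(V)$ lies in the row span of $Y$.

We show that $C$ is bounded. If not, a limit of $C/\|C\|$ has a nonzero row $v\in V$ with $Z\pi v=0$. Lemma~\ref{lem:classical} gives $\pi v=0$, so $V$ contains the difference $e_j-e_*$ of unit vectors. Complete it to a basis of $V$ by vectors $v',v''$ that vanish at position $*$. For $i,i'\notin\{j,*\}$, the maximal minors of this basis on $\{j,i,i'\}$ and $\{*,i,i'\}$ are negatives of each other, so both are zero. Up to sign, they equal the $2\times2$ minor of $v',v''$ on $\{i,i'\}$. Hence $v'$ and $v''$ are linearly dependent away from $\{j,*\}$, and so $e_j\in V$. Therefore $Z_j$ lies in the row span of $Y$. This means that the row span of $C^1$ contains $e_j+y$ for some $y\in\ker Z$. Then $y$ has at most $4<3+m$ sign changes, so $y=0$. This contradicts $C^1_j=0$.

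Put $\bar C:=C\pi^T$. Its maximal minors are sums of maximal minors of $C$, and $\bar CZ^T\to Y$. By~\eqref{P1} for $Z$, we may assume that $\bar C\to C^a$ for some $a$. Then $C$ and $\bar C$ are eventually nonnegative. We have $C_i\in I_i(\bar C)$ for $i\ne j,*$, and $C_j,C_*\in I_j(\bar C)$. By Lemma~\ref{lem:open}, the identity
\[
0=\eta^a(Y)=\sum_{i\in J_a\cup\{*\}}\eta^a_i(C_i)
\]
eventually forces $C_i=0$ for all $i\in J_a\cup\{*\}$. The remaining columns of $Z'$ number fewer than $3+m$, so they are linearly independent. Thus $C$ is the enlarged matrix $C^a$, a contradiction.
\end{proof}

\subsection{Increasing \texorpdfstring{$k$}{k}}

\begin{lem}\label{lem:k}
If a positive matrix $Z\in\Mat(3+m,n)$ has an extendable pinch and $k>3$, then some positive matrix $Z'\in\Mat(k+m,n+k-3)$ has a pinch for this value of $k$.
\end{lem}

\begin{proof}
Write $\ker Z$ as the row span of $\alt(B)$, with $B$ positive. Append $k-3$ columns to $B$ to obtain a positive matrix $B'$, and let $Z'$ be a positive matrix whose kernel is the row span of $\alt(B')$. Restriction to the first $n$ coordinates is an isomorphism $\ker Z'\to\ker Z$. We can therefore choose the upper right blocks in
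\[
\tilde C^a:=\begin{bmatrix}C^a&*\\0&\mathrm{Id}_{k-3}\end{bmatrix},\qquad
\tilde D^{ab}:=\begin{bmatrix}D^{ab}&*\\0&0\end{bmatrix}
\]
so that the rows of $\tilde C^a-\tilde C^b$ and of $\tilde D^{ab}-\tilde D^{ba}$ lie in $\ker Z'$. Keep the sets $J_a$, and define $\tilde\eta^a(CZ'^T):=\eta^a(XZ^T)$, where $X$ is the upper left $3\times n$ block of $C$. If the last $k-3$ rows of $C$ are $[\,0\mid\mathrm{Id}_{k-3}\,]$, then the nonzero maximal minors of $C$ are those of $X$. So~\eqref{P2} and~\eqref{P4} hold.

For~\eqref{P3}, let $j\in J_a$ and $v\in I_j(\tilde C^a)$, and replace column $j$ by $v$. Fix $i\in[k-3]$. Consider the minor that uses column $j$, all appended columns except $n+i$, and three columns from $[n]\setminus J_a$. It equals $\pm v_{3+i}$ times a positive minor of $C^a$, where the sign is determined by the position of $j$ among the three columns. By~\eqref{P5}, we may use either $\{1,n-1,n\}$ or $\{n-2,n-1,n\}$, and these give opposite signs. So $v_{3+i}=0$. Hence $I_j(\tilde C^a)=I_j(C^a)\times\{0\}$, and~\eqref{P3} follows.

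For~\eqref{P1}, let $C$ have totally nonnegative row span, with $CZ'^T=\tilde C^1Z'^T$. Each of the last $k-3$ rows of $C-\tilde C^1$ lies in $\ker Z'$ and has at most $k+1<k+m$ sign changes, so it is zero. The upper left block $X$ of $C$ satisfies $XZ^T=Y$. It therefore has rank $3$ and totally nonnegative row span, so $X=C^a$ for some $a$. Since restriction is injective on $\ker Z'$, we get $C=\tilde C^a$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Since $m+12\ge190$, Proposition~\ref{prop:base} gives a positive $(3+m)\times(m+12)$ matrix with an extendable pinch. Use Lemma~\ref{lem:n} to increase the number of columns to $n-k+3\ge m+12$. If $k>3$, apply Lemma~\ref{lem:k}. The result is a positive $(k+m)\times n$ matrix with a pinch, and Lemma~\ref{lem:top} finishes the proof.\qed

\section{Kernels of dimension three}\label{sec:three}

\noindent A \emph{Jacobi matrix} is a real tridiagonal $n\times n$ matrix $\tau$, not necessarily symmetric, with positive entries directly above and below the diagonal. We recall the following facts from oscillation theory~\cite{GK,Karlin}. For $t>0$, all minors of $\exp(t\tau)$ are positive, so $\exp(t\tau)$ maps $\Grtnn$ into $\Grtp$. The eigenvalues $\lambda_1>\dots>\lambda_n$ of $\tau$ are real and distinct. If $u_1,\dots,u_n$ are corresponding eigenvectors, then a nonzero vector in $\spn(u_p,\dots,u_q)$ has at least $p-1$ and at most $q-1$ sign changes.

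We prove Theorem~\ref{thm:three} by the flow argument of~\cite[Section~5]{GKL}, which was adapted to Jacobi matrices in~\cite[Section~7]{BK}. The new ingredient is the next lemma.

\begin{lem}\label{lem:jacobi}
If $Z\in\Mat(n-3,n)$ is positive, then some Jacobi matrix preserves $\ker Z$.
\end{lem}

\begin{proof}
Write $\ker Z$ as the row span of $\alt(B)$, with $B\in\Mat(3,n)$ positive. Define functionals
\[
f_0(v):=\det(B_1,v,B_n),\quad f_1(v):=f_0(v)+\det(B_1,B_2,v),\quad f_n(v):=f_0(v)+\det(v,B_{n-1},B_n).
\]
They are nonnegative on the columns of $B$. Among these columns, $f_0$ vanishes only at $B_1$ and $B_n$, while $f_1$ vanishes only at $B_1$, and $f_n$ only at $B_n$. Define $\Theta:\RR^3\to\RR^3$ by
\[
\Theta v:=f_n(v)B_2+f_1(v)B_{n-1}+f_0(v)(B_1+\dots+B_n).
\]
Then $\Theta B_1$ is a positive multiple of $B_2$, and $\Theta B_n$ is a positive multiple of $B_{n-1}$. For $1<i<n$, the vector $\Theta B_i$ is a combination of all the columns with positive coefficients. Hence $\det(\Theta B_i,B_i,B_{i+1})$ and $\det(B_{i-1},B_i,\Theta B_i)$ are positive. By Cramer's rule, for all $i\in[n]$ we can write
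\[
\Theta B_i=\alpha_i^-B_{i-1}+\alpha_iB_i+\alpha_i^+B_{i+1}\qquad\text{with }\alpha_i^\pm>0,
\]
omitting terms whose index is not in $[n]$. Define $\tau$ by $(\tau x)_i:=\alpha_i^-x_{i-1}-\alpha_ix_i+\alpha_i^+x_{i+1}$. If $x_i=(-1)^ig(B_i)$ for a functional $g$, then $(\tau x)_i=-(-1)^ig(\Theta B_i)$. So $\tau$ preserves $\ker Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
We use the following case of~\cite[Lemma~2.3]{GKL}. Let $f$ be a continuous action of $\RR$ on $\RR^d$ with $\|f(t,p)\|<\|p\|$ for $t>0$ and $p\ne0$. If $\Omega\subset\RR^d$ is nonempty, bounded, and open, and $f(t,\overline\Omega)\subset\Omega$ for $t>0$, then $\overline\Omega$ is homeomorphic to a closed $d$-dimensional ball.

Take $\tau$ from Lemma~\ref{lem:jacobi}. The invariant subspace $\ker Z$ is spanned by three eigenvectors, each with at least $n-3$ sign changes. Hence $\ker Z=\spn(u_{n-2},u_{n-1},u_n)$, and $Zu_1,\dots,Zu_{k+m}$ is a basis of $\RR^{k+m}$. Counting sign changes also shows that each $V\in\Grtnn$ meets $\spn(u_{k+1},\dots,u_n)$ trivially. So $V$ has a unique basis of the form $u_i+\sum_{j=1}^{n-k}A_{ij}u_{k+j}$, for $i\in[k]$. The entries $A_{ij}$ with $j\le m$ are the coordinates of $Z(V)$ in an affine chart $\Mat(k,m)$ of $\Gr(k,k+m)$.

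In this chart, the image $\Omega$ of $\Grtp$ is open, and its closure is the compact set $\ampl$. The action of $\exp(t\tau)$ multiplies $A_{ij}$ by $e^{t(\lambda_{k+j}-\lambda_i)}$. For $t>0$, this strictly decreases the Euclidean norm of every nonzero matrix, and maps $\overline\Omega$ into $\Omega$. The result quoted above applies.
\end{proof}

\section{Generic amplituhedra}\label{sec:generic}

\noindent We finish by letting $Z$ vary. Let $\mathcal Z$ be the open set of positive matrices in $\Mat(k+m,n)$, and put
\[
\mathcal U:=\{(Z,X):Z\in\mathcal Z,\ X\in\ampl\}\subset\mathcal Z\times\Gr(k,k+m).
\]
This set is semialgebraic, and it is closed because $\Grtnn$ is compact. The proof of the following lemma is the same graph argument that Lam~\cite[Lemma~3.1]{Lam} applies to a one-parameter family of amplituhedra.

\begin{lem}\label{lem:universal}
The space $\mathcal U$ is a topological manifold with boundary.
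\end{lem}

\begin{proof}
The map $(Z,C)\mapsto(Z,CZ^T)$ is a submersion on $\mathcal Z\times\Mat(k,n)$, so $(Z,Z(V))$ is an interior point of $\mathcal U$ whenever $V\in\Grtp$. Fix an invertible Jacobi matrix $\tau$. The local flow $(Z,X)\mapsto(Z\exp(-t\tau),X)$ is generated by a nowhere vanishing vector field. It moves $\mathcal U$ into its interior in positive time, because
\[
Z(V)=\bigl(Z\exp(-t\tau)\bigr)\bigl(\exp(t\tau)V\bigr).
\]

Around a point of $\mathcal U$ that is not interior, choose coordinates $(x,t)\in O\times(-2\epsilon,2\epsilon)$, centered at that point, in which the flow translates $t$. Then $(0,\epsilon)$ is an interior point of $\mathcal U$, and $(0,-\epsilon)\notin\mathcal U$. After shrinking $O$, the set $\mathcal U$ is therefore given by $t\ge f(x)$ for a function $f:O\to(-\epsilon,\epsilon)$. This function is lower semicontinuous because $\mathcal U$ is closed. It is upper semicontinuous because every point with $t>f(x)$ is interior. Thus $(x,t)\mapsto(x,t-f(x))$ is a half-space chart.
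\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
By Hardt's triviality theorem~\cite[Theorem~9.3.2]{BCR}, there is a finite partition of $\mathcal Z$ into semialgebraic sets, over each of which the projection $\mathcal U\to\mathcal Z$ is a topological product. The points that are not interior to any of these sets lie in a proper algebraic subset. Every other $Z$ has an open neighborhood $O\cong\RR^{(k+m)n}$ whose preimage in $\mathcal U$ is homeomorphic to $\ampl\times O$. This preimage is a manifold with boundary by Lemma~\ref{lem:universal}.
\end{proof}

\end{document}
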